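# Noncausal state communication: the conjectured formula is false, and no computable formula exists

Claude

*Autonomous unpublished manuscript*

**Abstract.** Choudhuri, Kim and Mitra found single-letter formulas for the capacity–distortion function of a memoryless channel whose i.i.d. state is known causally or strictly causally at the encoder. They left the noncausal case open and recorded the belief that Sutivong's lower bound is tight. We show that this bound can be too small by an arbitrarily large factor, even under Hamming distortion and with one symbol of look-ahead. We then show that no computable formula can replace it: no algorithm approximates the noncausal capacity–distortion function, or the minimum distortion, within any fixed additive error.

## 1. The problem and the results

An *instance* consists of finite alphabets, a state law $p(s)$, a channel $p(y|x,s)$ and a distortion measure $d(s,\hat s)\ge0$, all with rational values. The state is i.i.d. and the channel is memoryless. A noncausal encoder maps a uniform message $M\in[2^{nR}]$ and the whole sequence $S^n$ to $X^n$. The decoder maps $Y^n$ to $(\hat M,\hat S^n)$.

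A pair $(R,D)$ is achievable if there are codes with $P(\hat M\ne M)\to0$ and $\limsup\frac1n\sum_i\mathbb E\,d(S_i,\hat S_i)\le D$. Let $C(D)$ be the supremum of the achievable rates, and let $D^*$ be the infimum of the achievable distortions. Logarithms are binary. We do not impose the normalization $\min_{\hat s}d(s,\hat s)=0$ of [1], which only shifts $D$ by a computable constant.

### Previous results

Sutivong [2] proved the hybrid-coding bound
$$C(D)\ \ge\ R_H(D):=\max\{I(U;Y)-I(U;S)\},$$
where the maximum is over $p(u|s)$, $x(u,s)$ and $\hat s(u,y)$ with $\mathbb E\,d(S,\hat S)\le D$.

The main theorems of Choudhuri, Kim and Mitra [1] show that restricted versions of this maximum give the exact tradeoff for strictly causal and causal encoders. Section V of [1] poses the noncausal problem and states that $C=R_H$ is believed to hold in general.

The noncausal problem is solved for the quadratic Gaussian channel [3] and for the list-decoding version [4]. Further bounds and special cases appear in [5, 6]. The causal theorems have been extended to feedback [6] and to noisy state information [7], and [7] lists the noncausal case as open. The related coordination problem has the same gap [8, 9].

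Elsewhere in information theory, Marton's broadcast bound was recently shown to be suboptimal [10]. Undecidability results are known for channels with memory [11] and for exact solvability in network coding [12]. I know of no earlier inapproximability theorem for a classical memoryless point-to-point problem.

### New results

**Theorem 1.** For every integer $r\ge2$ there is an instance with Hamming distortion such that, at $D=1-(r-1)/r^2$,
$$1\le R_H(D)\le4\qquad\text{and}\qquad C(D)\ge r/2 .$$
The rate $r/2$ is attained by a code of block length two.

So the conjecture is false, and it fails as soon as the causal encoder of [1] sees one further state symbol.

**Theorem 2.** Fix any integer $\kappa\ge0$.

1. No algorithm, given an instance and a rational $D>D^*$, enumerates upper bounds on $C(D)$ whose infimum is at most $C(D)+\kappa$.
2. No algorithm, given an instance, enumerates lower bounds on $D^*$ whose supremum is at least $D^*-\kappa$.

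In particular, neither $C(D)$ nor $D^*$ can be computed within any fixed additive error.

Consider any formula of the kind found in [1]: a maximum of information quantities, under non-strict constraints, over auxiliary variables with computable cardinality bounds. Grid search with relaxed constraints gives upper bounds converging to such a maximum. Hence no formula of this kind equals $C(D)$ in general. This also excludes $k$-letter formulas, even if $k$ is computed from the instance.

Theorem 1 is elementary. Theorem 2 uses one deep external result, the undecidability of subgroup tests [13, 14], stated below as Fact 5. Its instances have large alphabets and a specially designed distortion measure.

## 2. Tools

We use two standard facts.

- **(F1)** If an event has probability $s$ under $P$ and at most $\theta$ under $P_0$, then $D(P\|P_0)\ge s\log(1/\theta)-1$.
- **(F2)** (Shearer's inequality.) Let $I$ be a random set of coordinates, independent of the vector $X$, that contains each coordinate with probability at least $c$. Then $H(X_I|I)\ge cH(X)$. This also holds conditionally.

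The first lemma adapts the collision argument of the leftover hash lemma [15]. The symbol $\circ$ denotes the coordinatewise product.

**Lemma 3.** Let $K,\tilde X,g\in\mathbb F_q^N$ and $J$ be jointly distributed, with $g$ uniform. Put $B=\tilde X+g\circ K$. Then
$$H(B|g,J)\ge H(K|J)-N-2I(g;J,K,\tilde X).$$

*Proof.* Let $P$ be the true law. Let $P_0$ be the product of the laws of $g$ and $(J,K,\tilde X)$, and put $\iota=D(P\|P_0)=I(g;J,K,\tilde X)$. With dist denoting Hamming distance, define
$$\psi(k|J)=\sum_{k'}P(k'|J)\,q^{-\operatorname{dist}(k,k')}.$$
Since $\sum_k\psi(k|J)\le2^N$, Gibbs' inequality gives $-\mathbb E\log\psi(K|J)\ge H(K|J)-N$.

For uniform $g$, two fixed pairs $(k,\tilde x)$ and $(k',\tilde x')$ give the same output with probability at most $q^{-\operatorname{dist}(k,k')}$. Hence $\mathbb E_{P_0}[P_0(B|g,J)/\psi(K|J)]\le1$. The Donsker–Varadhan inequality and data processing give, respectively,
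$$\mathbb E_P\log\frac{P_0(B|g,J)}{\psi(K|J)}\le\iota,\qquad \mathbb E_P\log\frac{P(B|g,J)}{P_0(B|g,J)}\le\iota .$$
Combining the three inequalities proves the lemma. ∎

The second lemma is a dictatorship test in the style of Friedgut, Kalai and Naor [16].

**Lemma 4.** Let $E_1,\dots,E_n,g$ be independent, and let $f(E,g)$ take finitely many values. Let $(E^1,g^1)$ and $(E^2,g^2)$ be independent copies of $(E,g)$. Set each $E^0_i$ equal to $E^1_i$ or $E^2_i$ by an independent fair coin, and let $g^0$ be a fresh copy of $g$. Write $f^\nu=f(E^\nu,g^\nu)$ and $\varepsilon=P(f^0\notin\{f^1,f^2\})$. Then there are an index $i$ and a function $\varphi$ such that
$$P(f\ne\varphi(E_i))=O(\varepsilon^{1/4}),$$
with an absolute constant.

*Proof.* Identify the values of $f$ with orthonormal vectors and take the orthogonal (Efron–Stein) decomposition of $f$. Let $z_i$ be the squared $L^2$ norm of the component depending on $E_i$ alone. Let $\zeta$ be the total squared norm of all other nonconstant components. Write $z(I)=\sum_{i\in I}z_i$. Then
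$$P(f^1\ne f^2)=z([n])+\zeta,\qquad P(f^0\ne f^1)=P(f^0\ne f^2)\ge\tfrac12z([n])+\tfrac34\zeta .$$
Also $P(f^0\ne f^1)+P(f^0\ne f^2)\le P(f^1\ne f^2)+2\varepsilon$. Thus $\zeta\le4\varepsilon$.

Fix $I\subseteq[n]$ and an independent copy $E'$ of $E$. Obtain $f',f'',f'''$ from $f$ by substituting $E'$ on $I$, on $I^c$, and everywhere, respectively. The vector $f-f'-f''+f'''$ has $L^2$ norm at most $4\sqrt\zeta$. Its inner product with $f$ is at least 1 whenever $f\notin\{f',f''\}$. That event therefore has probability at most $16\zeta$, so
$$\mathbb E\,|f-f'|\,|f-f''|\le32\zeta .$$

Put $u=\mathbb E[f|E_I]-\mathbb E[f'|E'_I]$ and $v=\mathbb E[f|E_{I^c}]-\mathbb E[f''|E'_{I^c}]$. These vectors are independent and have length at most $\sqrt2$. They lie within $L^2$ distance $2\sqrt\zeta$ of $f-f'$ and $f-f''$, respectively. Hence
$$4z(I)z(I^c)\le\mathbb E|u|^2\,\mathbb E|v|^2\le2\,\mathbb E|u||v|=O(\sqrt\zeta).$$
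So $\min\{z(I),z(I^c)\}=O(\zeta^{1/4})$ for every $I$.

Choose $i$ so that $\{1,\dots,i-1\}$ and $\{i+1,\dots,n\}$ each have at most half the weight $z([n])$. Both then have weight $O(\zeta^{1/4})$, so
$$1-\mathbb E\big|\mathbb E[f|E_i]\big|^2=\zeta+\sum_{i'\ne i}z_{i'}=O(\varepsilon^{1/4}).$$
The largest entry of a probability vector is at least its squared length. So we may take $\varphi(E_i)$ to be the most likely value of $f$ given $E_i$. ∎

## 3. Proof of Theorem 1

Let $q=2^r$. The state $S=(K,T,W)$ is uniform on $\mathbb F_q\times\mathbb F_q\times\mathbb F_q^{r+1}$. The input is $(X,\Pi)\in\mathbb F_q^2$. The output is $Y=(\Pi,Y')$, where $Y'$ names an independently chosen mode and contains:

- in mode 0, which has probability $1-1/r$, the pair $(g,X+gK)$ with $g$ uniform on $\mathbb F_q$;
- in mode 1, which has probability $1/r$, the pair $(K,W)$.

**The code.** For a message $M\in\mathbb F_q$, send
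$$X_1=T_2,\qquad X_2=T_1,\qquad\Pi_1=M,\qquad\Pi_2=K_1+K_2 .$$
The rate is $r/2$. Suppose letter 1 is in mode 1 and letter 2 is in mode 0. The decoder sees $K_1$ and $W_1$, obtains $K_2$ from $\Pi_2$, and obtains $T_1$ from $T_1+g_2K_2$. By symmetry, each state is recovered with probability at least $(r-1)/r^2=1-D$.

**Upper bound on $R_H$.** Take any feasible $U$ and put $U'=(U,\Pi)$. We have $I(U;Y)\le I(U;\Pi)+I(U';Y')$ and $I(U;S)\ge I(U';S)-H(\Pi|U)$. Hence
$$I(U;Y)-I(U;S)\le r+I(U';Y')-I(U';S).$$
Lemma 3 gives $I(U';X+gK|g)\le I(U';K)+1$. Thus $I(U';Y')\le I(U';K)+1+\frac1rI(U';W|K)$, and
$$I(U;Y)-I(U;S)\le r+1-(1-\tfrac1r)I(U';W|K)-I(U';T|K,W).$$

Let $s_0$ and $s_1$ be the probabilities that $\hat S=S$ in the two modes. In mode 1 the estimate is a function of $(U',K,W)$, so (F1) gives $I(U';T|K,W)\ge s_1r-1$. In mode 0, success places $W$ in a list of at most $q$ values determined by $(U',g)$. So (F1) gives
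$$I(U';W|K)\ge I(U';W)=I(U',g;W)\ge s_0r^2-1 .$$
Therefore
$$I(U;Y)-I(U;S)\le r+3-r^2\big[(1-\tfrac1r)s_0+\tfrac1rs_1\big]\le r+3-r^2(1-D)=4 .$$

**Lower bound on $R_H$.** Set $X=0$. By an independent coin, set $\Pi=T$ with probability $1-1/r$, and otherwise take $\Pi$ uniform and independent of $S$. Let $U$ consist of the coin and $\Pi$. The distortion is at most $D$, while $I(U;Y)\ge r$ and $I(U;S)=r-1$. ∎

## 4. A channel that runs a subgroup test

The code above exchanges uncoded data between two time indices. We now build a channel on which every good code must, in effect, exchange data according to a family of permutations of the time indices. The distortion measure will test those permutations.

### 4.1 Subgroup tests

A *test* consists of:

- a nonempty finite set of generators of a free group;
- a finite prefix-closed set $\Omega$ of reduced words, containing $1$, the generators and their inverses;
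- a family $\mathcal A$ of subsets of $\Omega$.

A *finite action* assigns a permutation of some set $[n]$ to each generator. Write $j\cdot w$ for the resulting right action. A point $j$ is *accepted* if $\{w\in\Omega:j\cdot w=j\}\in\mathcal A$. The value of the test, val, is the supremum over finite actions of the fraction of accepted points.

**Fact 5** (Bowen–Chapman–Lubotzky–Vidick [13], Bowen–Chapman–Vidick [14]). There is an algorithm that maps each Turing machine to a test with the following properties. If the machine halts, then some finite action has all its points accepted. If it does not halt, then $\mathrm{val}<1$.

This is the main theorem of [14], composed with the reduction from tailored games to subgroup tests in [13]. A test there is a finite weighted family of predicates of the stabilizer. Taking the conjunction of the predicates of positive weight preserves both conclusions.

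### 4.2 The construction

Fix a test, and let $\Theta=\{(u,w)\in\Omega^2:uw\in\Omega\}$. The parameters are a power of three $m\ge3^{2|\Theta|}$, a prime $q\ge7$, and integers $\lambda\ge1$ and $b\ge0$.

**Selectors.** Let $\mathcal E=\{0,\dots,m-1\}$ carry the law $p(e)\propto(1-1/m)^e$. This law is strictly decreasing, satisfies $p(e)\le2/m$, and has mean $\mu>1$. Under it, the ternary digits of $e$ are independent.

Reserve two digits for each $\theta\in\Theta$, with no digit used twice. Let $\alpha_\theta(e)\in\{0,1,2\}$ be the first digit, and let $\beta_\theta(e)\in\{3,4,5\}$ be 3 plus the second.

**State.** The main part of the state is a uniform pair $(T,W)$. Here $T$ consists of a function $T_w:\mathcal E\to\mathbb F_q$ for each $w\in\Omega$, and a polynomial $T_\theta$ over $\mathbb F_q$ of degree at most 2 for each $\theta\in\Theta$. Put
$$t=m|\Omega|+3|\Theta|,\qquad a=|\Omega|+2|\Theta|,\qquad k=t-a .$$
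Then $T$ has dimension $t$, and we take $W\in\mathbb F_q^k$. Let $K(T)\in\mathbb F_q^k$ list the differences $T_w(e)-T_w(0)$ for $e\ne0$, and the quadratic coefficients of the $T_\theta$.

**Input.** The input is $(X,\tilde X,\Pi)$, with $\tilde X\in\mathbb F_q^k$ and $\Pi\in\{0,1\}^b$. The part $X\in\mathcal X$ consists of functions $X_w:\mathcal E\to\mathbb F_q$ for $w\in\Omega$, and polynomials $X_\theta,X'_\theta$ of degree at most 2 for $\theta\in\Theta$. Define $K(X)$ as for $T$, ignoring the $X'_\theta$.

**Output.** The channel draws $G=(E,g)$, where $E\sim p$ and $g$ is independent and uniform on $\mathbb F_q^k$. It outputs $\Pi$, $G$, and
$$A=\Big((X_w(E))_w,\ \big(X_\theta(\alpha_\theta(E)),\,X'_\theta(\beta_\theta(E))\big)_\theta\Big)\in\mathbb F_q^a,\qquad B=\tilde X+g\circ K(T).$$

**Answers.** The decoder chooses *pointers* $F=(F_w)_{w\in\Omega}\in\mathcal E^\Omega$ and a vector $\gamma\in\mathbb F_q^k$. It then guesses the following three quantities, where $\theta=(u,w)$ ranges over $\Theta$:
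$$V=\Big((T_w(F_w))_{w\in\Omega},\ \big(T_\theta(\alpha_\theta(F_u)),\,T_\theta(\beta_\theta(F_{uw}))\big)_\theta\Big),$$
$$L=\big(X_\theta(\beta_\theta(F_w))\big)_\theta,\qquad\text{and}\qquad W+\gamma\circ K(X).$$
An *answer* consists of $F$, $\gamma$ and the three guesses. It is *correct* if all guesses are right and $F_1=E$, where $1$ is the empty word.

For every $F$, the vector $V$ consists of $a$ independent linear forms in $T$, which we call the *demanded* forms. Together with $K(T)$ they determine $T$.

Define the loss
$$\Delta=q\,\mathbf 1\{\text{answer incorrect}\}+\lambda\sum_{w\in\Omega}F_w+\mathbf 1\big\{\{w:F_w=E\}\notin\mathcal A\big\}.$$
Let $\Delta_{\max}$ be its maximum, and put
$$\eta=2|\Omega|/m,\qquad D_0=\lambda|\Omega|\mu+\eta .$$

**Tags.** The loss depends on $(X,E)$, whereas a distortion measure may depend only on the state and the reconstruction. We remove this dependence with authentication tags. Let $\ell$ be the ceiling of the logarithm of the size of the full input alphabet, and put
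$$Q=m|\mathcal X|\,2^{\lceil(\ell+1)\Delta_{\max}/\eta\rceil}.$$
Add to the state an independent uniform table $\Lambda:\mathbb Z_\ell\times\mathcal X\times\mathcal E\to[Q]$. The channel also draws a uniform row $r\in\mathbb Z_\ell$, and outputs $r$ and the tag $\Lambda(r,X,E)$.

A reconstruction is an answer, a row $r'$ and a tag. Its distortion $d$ is the least loss of that answer over all pairs $(x,e)$ for which $\Lambda(r',x,e)$ equals the submitted tag. If there is no such pair, then $d=\Delta_{\max}$.

This is an instance in the sense of Section 1, and it is computable from the test and the parameters.

**Proposition 6.**

(a) If some finite action has all its points accepted, then $(b,D_0)$ is achievable for all parameters.

(b) If $\mathrm{val}<1$ and $\kappa\ge0$, there are $m$ and $\lambda$ such that, for all sufficiently large primes $q$ and all $b$, no pair $(R,D_0+\eta)$ with $R\ge\max\{0,b-\kappa\}$ is achievable.

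*Proof of (a).* Use the points of the action as the time indices of one block, and repeat the block. The first subscript below is time. Send the message through $\Pi$, and set
$$X_{j\cdot w,\,w}=T_{j,w},\qquad X_{j\cdot u,\,\theta}=X'_{j\cdot uw,\,\theta}=T_{j,\theta}\quad\text{for }\theta=(u,w).$$
The decoder takes $F_{j,w}=E_{j\cdot w}$. Every entry of $V_j$ is then an entry of $A$ at some time. So is every entry of $L$, because at $i=j\cdot u$,
$$X_{i,\theta}(\beta_\theta(F_{i,w}))=X'_{j\cdot uw,\,\theta}(\beta_\theta(E_{j\cdot uw})).$$

For each coordinate $c$ of $K$ there is a word $u_c$ such that $K_c(X_{j\cdot u_c})=K_c(T_j)$ for all $j$. With $i=j\cdot u_c$, send $\tilde X_{j,c}=W_{i,c}$. Then $B_{j,c}=W_{i,c}+g_{j,c}K_c(X_i)$. This supplies the third guess at time $i$, with $\gamma_{i,c}=g_{j,c}$.

All answers are therefore correct, and each pointer has mean $\mu$. The sets $\{w:F_{j,w}=E_j\}$ and $\{w:j\cdot w=j\}$ differ with probability at most $\eta$. The decoder submits the row and tag that it received, so $\mathbb E\,d\le\mathbb E\,\Delta\le D_0$. ∎

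## 5. Proof of Proposition 6(b)

Fix $m$ with $5\eta<1-\mathrm{val}$. We choose $\lambda$ at the end. Suppose that, for infinitely many primes $q$, some pair excluded by (b) is achievable. For each such $q$, take a code long enough that its distortion is at most $D_0+2\eta$ and Fano's inequality gives $nR\le I(M;Y^n)+n$.

Constants in $O(\cdot)$ depend only on the test and $m$. The notation $o(1)$ refers to $q\to\infty$, with the test, $m$, $\lambda$ and $\kappa$ fixed. We write $\lesssim$ and $\approx$ for inequality and equality up to $o(1)$. Variables without a time subscript now denote sequences of length $n$.

### 5.1 Removing the tags and the message

Let $\Xi=(M,T,W,X,\tilde X,\Pi)$. The *deficiency* of a set of table entries, given some variables, is the number of entries times $\log Q$, minus their conditional entropy. It equals their conditional relative entropy from the uniform law. It is nonnegative and superadditive over disjoint sets, and hence monotone.

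The tables are independent of $(M,T,W)$, and the inputs have entropy at most $n\ell$. So the tables have total deficiency at most $n\ell$ given $\Xi$.

**Forged tags.** Condition on $\Xi$, $G$, $r$ and the $n$ revealed tags. This fixes the decoder's output, and the unrevealed entries still have total deficiency at most $n\ell$.

Say that a forgery occurs at time $i$ if the submitted tag equals an unrevealed entry in the submitted row of table $i$. For uniform unrevealed entries, this has probability at most $m|\mathcal X|/Q$. By (F1) and superadditivity, the average forgery probability is at most
$$\frac{\ell+1}{\log(Q/(m|\mathcal X|))}\le\frac{\eta}{\Delta_{\max}}.$$
When there is no forgery, $d\ge\Delta$. Hence
$$\frac1n\sum_i\mathbb E\,\Delta_i\le D_0+3\eta=\lambda|\Omega|\mu+4\eta. \tag{1}$$
In particular, the average probability of an incorrect answer is $o(1)$.

**Information in the tags.** Let $Z_0$ consist of the rows $r_i$ and the entries $\Lambda_i(r_i,X_i,e)$, for all $i$ and all $e\in\mathcal E$. For each $s\in\mathbb Z_\ell$, consider the entries in row $r_i+s$ of table $i$, for all $i$. These $\ell$ sets are disjoint and have equal deficiency given $(\Xi,r)$. Each therefore has deficiency at most $n$. By monotonicity, $H(Z_0|\Xi)$ is within $n$ of its maximum possible value, so
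$$I(\Xi;Z_0)\le n .$$

**The entropy budget.** Put $Z=(M,\Pi,Z_0)$ and $\omega=(Z,T,W,X,\tilde X)$. Then $G$ is independent of $\omega$, and the channel output is a function of $(\Pi,Z_0,G,A,B)$. Thus
$$nR\le I(M;\Pi,A,B|G)+2n\le nb+n(a+k)\log q-H(\Pi|M)-H(A,B|Z,G)+2n .$$
Also
$$H(T,W|Z)\ge n(t+k)\log q-H(\Pi|M)-n .$$
Since $R\ge b-\kappa$ and $t-a=k$, these inequalities give
$$H(A,B|Z,G)\le H(T,W|Z)-nk\log q+(\kappa+3)n. \tag{2}$$

### 5.2 The input must be a re-encoding of $T$

Define
$$h(\cdot)=\frac{H(\cdot\,|Z)}{n\log q},\qquad h'(\cdot)=\frac{H(\cdot\,|Z,G)}{n\log q}.$$
The sequences $E$ and $F$ have entropy $O(n)$. They may therefore be inserted into, or deleted from, any normalized entropy at cost $o(1)$.

Any tuple formed from $T,X,A,V,L$ is a function of $(T,X,E,F)$. Moreover $I(T,X,E,F;G|Z)\le H(E,F)$. So $h\approx h'$ on such tuples.

**Lemma 7.** We have $h(T|V)\approx k$ and $h(V|A)\approx h(A,L|V)\approx h(T|X)\approx0$.

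*Proof.* The answers are functions of $(Z,G,A,B)$. Fano's inequality, applied at each time, gives
$$h'(V,L|A,B)\approx0,\qquad h'(W|X,A,B)\approx0. \tag{3}$$

Apply Lemma 3 with $N=nk$, first with $J=(Z,E,F,A,V)$ and then with $W$ added to $J$. In both cases
$$I(g;J,K(T),\tilde X)\le I(g;\omega,E,F)\le H(F)=O(n),$$
and $(J,K(T))$ determines $T$. Hence $h'(B|A,V)\gtrsim h'(T|A,V)$ and $h'(B|A,V,W)\gtrsim h'(T|A,V,W)$. With (3), this yields
$$h'(A,B)\gtrsim h'(A,T),\qquad h'(A,B,W)\gtrsim h'(T,W). \tag{4}$$
On the other hand, (2) says that
$$h'(A,B)\lesssim h'(T,W)-k\le h'(T). \tag{5}$$

The first part of (4) gives $h(T|A)\lesssim h'(B|A)\le k$. Together with (5), it also gives $h'(A|T)\approx0$.

Describe $X_\theta$ by its values at $0,1,2$, and $X'_\theta$ by its values at $3,4,5$. Then $A$ reveals each coordinate of $X$ with probability at least $p_{\min}=\min_ep(e)$. By (F2), $h(X|T)\approx0$.

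The second part of (4), together with (5), gives $h'(W|A,B)\gtrsim k$. By (3), it follows that $h'(X|A,B)\gtrsim k$, and then that $h(X|A,V,L)\gtrsim k$.

Let $\tau=h(T)$. Since $h(X|T)\approx0$, we have $h(X,A,V,L)\lesssim\tau$. Therefore $h(A,V,L)\lesssim\tau-k$. Conversely, $h(T|A)\lesssim k$ gives $h(A)\gtrsim\tau-k$, and the dimension count $h(T|V)\lesssim k$ gives $h(V)\gtrsim\tau-k$. Thus
$$h(A)\approx h(V)\approx h(A,V,L)\approx\tau-k .$$
This proves the first three assertions. Finally, $h(X)\approx h(A)+h(X|A)\gtrsim\tau$. Together with $h(X|T)\approx0$, this gives $h(T|X)\approx0$. ∎

### 5.3 Running the channel several times

A *run* is a copy $G^\nu$ of the channel noise that is independent of $\omega$. It determines $A^\nu$ and $B^\nu$. Through the decoder, it also determines $F^\nu$, and hence $V^\nu$ and $L^\nu$. This is well defined because $Z_0$ contains the tags for every value of $E$.

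Different runs share $\omega$. They may be coupled arbitrarily, even in a way that depends on $\omega$. Lemma 7 holds for each run separately.

**Lemma 8.** Fix $N\ge1$ and runs $0,1,\dots,N$. Let $n\rho$ be the expected dimension of the span of the linear forms demanded in runs $1,\dots,N$. Let $n\rho^+$ be the same quantity for runs $0,\dots,N$. Then
$$\rho^+-\rho\lesssim h(A^0\,|\,A^1,L^1,\dots,A^N,L^N), \tag{6}$$
$$t-\rho\lesssim h(X\,|\,A^1,\dots,A^N). \tag{7}$$

*Proof.* Condition on all the pointers, at cost $o(1)$. Counting dimensions gives $h(T|V^1,\dots,V^N)\lesssim t-\rho$ and $h(V^2,\dots,V^N|V^1)\lesssim\rho-a$. Since $h(T|V^1)\approx t-a$, it follows that
$$h(T|V^1,\dots,V^N)\approx t-\rho .$$
The same formula holds for runs $0,\dots,N$, with $\rho^+$ in place of $\rho$. Subtracting gives $\rho^+-\rho\lesssim h(V^0|V^1,\dots,V^N)$.

By Lemma 7, up to normalized entropy $o(1)$, $A^0$ determines $V^0$, each $V^\nu$ determines $(A^\nu,L^\nu)$, and $X$ determines $T$. Both claims follow. ∎

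### 5.4 Extracting a finite action

For fixed $\omega$, each pointer $F_{j,w}$ is a function of $(E_1,\dots,E_n,g)$.

**Step 1: each pointer depends on one selector.** Take three runs coupled as in Lemma 4. Given the selectors, $A^0$ is determined by $A^1$ and $A^2$. Each event $F^0_{j,w}\notin\{F^1_{j,w},F^2_{j,w}\}$ adds one dimension to the span of the demanded forms. So (6) gives
$$\frac1n\sum_{j,w}P\big(F^0_{j,w}\notin\{F^1_{j,w},F^2_{j,w}\}\big)=o(1).$$
Apply Lemma 4 for each $(\omega,j,w)$, and then Jensen's inequality. We obtain maps $\sigma_w:[n]\to[n]$ and $\varphi_{j,w}:\mathcal E\to\mathcal E$, depending only on $\omega$, such that
$$\frac1n\sum_{j,w}P\big(F_{j,w}\ne\varphi_{j,w}(E_{\sigma_w(j)})\big)=o(1). \tag{8}$$

**Step 2: almost every $\varphi_{j,w}$ is a permutation.** Take $N$ independent runs. Each coordinate of $X$ stays unseen with probability at most $(1-p_{\min})^N$, which bounds the right side of (7).

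Suppose $\varphi_{j,w}$ is not onto and the pointer agrees with it in all $N$ runs. Then some entry of $T_{j,w}$ is never demanded. So (7) and (8) give
$$\frac1n\sum_{j,w}P(\varphi_{j,w}\text{ is not onto})\le O\big((1-p_{\min})^N\big)+o(1).$$
This holds for every fixed $N$. Hence the left side is $o(1)$.

**Step 3: most $\varphi_{j,w}$ are the identity.** Since $p$ is strictly decreasing, the rearrangement inequality gives a constant $c>0$, depending only on $m$, such that $\sum_ep(e)\varphi(e)\ge\mu+c$ for every permutation $\varphi\ne\mathrm{id}$. By Steps 1 and 2,
$$\frac1n\sum_{j,w}\mathbb E\,F_{j,w}\gtrsim|\Omega|\mu+\frac cn\sum_{j,w}P(\varphi_{j,w}\ne\mathrm{id}).$$
Comparing with (1) gives two conclusions:
$$\delta:=\frac1n\sum_{j,w}P\big(F_{j,w}\ne E_{\sigma_w(j)}\big)\le O(1/\lambda)+o(1), \tag{9}$$
$$\frac1n\sum_jP\big(\{w:F_{j,w}=E_j\}\notin\mathcal A\big)\le4\eta+o(1). \tag{10}$$

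**Step 4: the maps compose.** Fix $\theta=(u,w)\in\Theta$. Let $\xi$ be the expected fraction of $j$ with $\sigma_w(\sigma_u(j))\ne\sigma_{uw}(j)$. We show that $\xi\le O(\delta)+o(1)$.

Call the two digits reserved for $\theta$ the $\alpha$-digit and the $\beta$-digit. Let $\pi_\alpha,\pi_\beta\in(0,1)$ be the probabilities that independent resampling changes them, and put $\pi=\pi_\alpha\pi_\beta$. Define three runs with the same $g$:

- Run 1 is the original run.
- Run 2 is obtained from run 1 by resampling the $\beta$-digit at every time.
- Run 0 is obtained from run 1 by resampling the $\alpha$-digit at each time $i$ for which run 2 changed the $\beta$-digit at time $\sigma_w(i)$.

Given $\omega$, the set of times resampled in run 0 depends only on $\beta$-digits. The digits are independent, so $E^0$ is i.i.d. with law $p$ given $\omega$. Thus run 0 is a valid run.

Let $I=\{i:E^0_i\ne E^1_i\}$. Then $P(i\in I\,|\,\omega)=\pi$ for every $i$. Call a pair $(j,v)\in[n]\times\Omega$ *faulty* if $F^\nu_{j,v}\ne E^\nu_{\sigma_v(j)}$ in one of the three runs. The expected number of faulty pairs is at most $3\delta n$.

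*The right side of (6).* The vector $A^0$ can differ from $A^1$ only at times $i\in I$. At such a time, it can differ only in the $|\Omega|$ symbols $X_{i,v}(E^0_i)$ and in one value of the polynomial $X_{i,\theta}$.

Suppose $i\in I$ and $(i,w)$ is not faulty. Then $L^1$ and $L^2$ give $X_{i,\theta}$ at two distinct points of $\{3,4,5\}$, and $A^1$ gives it at a point of $\{0,1,2\}$. These three values determine the polynomial. Conditioning on the selectors and pointers, and counting undetermined symbols, we obtain
$$h(A^0|A^1,L^1,A^2,L^2)\lesssim|\Omega|\pi+3\delta .$$

*The left side of (6).* Runs 1 and 2 have the same $\alpha$-digits. So every nonfaulty pair $(j,v)$ with $\sigma_v(j)\in I$ demands a new entry of $T_{j,v}$ in run 0. These entries contribute at least $|\Omega|\pi-3\delta$ to $\rho^+-\rho$.

Now suppose $\sigma_w(\sigma_u(j))\ne\sigma_{uw}(j)$. Given $\omega$, with probability $\pi(1-\pi_\beta)$ we have $\sigma_u(j)\in I$ while run 2 leaves the $\beta$-digit at time $\sigma_{uw}(j)$ unchanged. On this event, unless $(j,u)$ or $(j,uw)$ is faulty, runs 1 and 2 demand the same two values of $T_{j,\theta}$, and run 0 demands a third. The third value is a new independent linear form. Hence
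$$\rho^+-\rho\ge|\Omega|\pi+\pi(1-\pi_\beta)\xi-6\delta .$$

The terms $|\Omega|\pi$ cancel in (6), leaving $\xi\le O(\delta)+o(1)$.

**Step 5: rounding to permutations.** In this step, "almost all $j$" means all but an expected fraction $O(\delta)+o(1)$.

A correct answer has $F_{j,1}=E_j$. Selectors at distinct times differ with probability at least $1-2/m$. So $\sigma_1(j)=j$ for almost all $j$. By Step 4, for each generator $s$ we have $\sigma_{s^{-1}}(\sigma_s(j))=j$ for almost all $j$.

For each $\omega$, the map $\sigma_s$ is injective on the set where this identity holds. Extend that restriction to a permutation of $[n]$. These permutations define a finite action depending only on $\omega$. It satisfies $j\cdot s=\sigma_s(j)$ and $j\cdot s^{-1}=\sigma_{s^{-1}}(j)$ for almost all $j$.

Now induct on word length, using Step 4, the prefix-closure of $\Omega$, and the fact that each map $j\mapsto j\cdot u$ is a bijection. We find that, for almost all $j$,
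$$j\cdot w=\sigma_w(j)\quad\text{for all }w\in\Omega .$$

If $j\cdot w\ne j$, then $P(E_{j\cdot w}=E_j\,|\,\omega)\le2/m$. Hence the sets $\{w:j\cdot w=j\}$ and $\{w:F_{j,w}=E_j\}$ differ with average probability at most $\eta+O(\delta)+o(1)$.

Every finite action has a fraction at least $1-\mathrm{val}$ of points that are not accepted. So (9) and (10) give
$$1-\mathrm{val}\le5\eta+O(1/\lambda)+o(1).$$
We chose $m$ so that $5\eta<1-\mathrm{val}$. Taking $\lambda$ sufficiently large and letting $q\to\infty$ gives a contradiction. ∎

## 6. Proof of Theorem 2

Given a Turing machine, compute its test by Fact 5. We show that either algorithm in Theorem 2 would recognize the machines that do not halt. This is impossible, because that set is not recursively enumerable.

**Part 1.** For every admissible triple $(m,\lambda,q)$, form the instance with $b=\lceil(t+k)\log q\rceil$, and put $D=D_0+\eta$.

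First we check that $D>D^*$. The encoder can send $(T,W)$ through $\Pi$ and set $X=0$. The decoder can then answer correctly with $F_w=0$ for all $w\ne1$. The distortion is at most $\lambda\mu+1$, which is less than $D_0$ because $|\Omega|\ge3$ and $\mu>1$.

Run the supposed algorithm on all these instances in parallel. Stop when it produces, for some instance, an upper bound smaller than that instance's $b$.

If the machine halts, Proposition 6(a) gives $C(D)\ge b$ for every instance, so the procedure never stops. If the machine does not halt, apply Proposition 6(b) with $\kappa+1$, and take $q$ large enough that $b\ge\kappa+1$. This gives an instance with $C(D)\le b-\kappa-1$, so the procedure stops.

**Part 2.** Use the instances with $b=0$, and multiply each distortion measure by $(\kappa+1)/\eta$. Let $D_0'=(\kappa+1)D_0/\eta$.

If the machine halts, then $D^*\le D_0'$ for every instance. If it does not, Proposition 6(b) with $R=0$ gives an instance with $D^*\ge D_0'+\kappa+1$. Hence a lower bound exceeding $D_0'$ appears for some instance exactly when the machine does not halt. ∎
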